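# Beyond base 2 for the chromatic number of ℝⁿ with multiple forbidden distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\overline\chi(\mathbb R^n;m)\ge 2.02^{mn}$ for all large $n$ and all $m\ge1$. The best previous base was $2$, even for one distance. For the distances $1,\sqrt2,\dots,\sqrt m$ we raise the constant $0.7998$ in Naslund's bound to $1.514$, which solves a problem he posed. We also show that the optimal constant as $m\to\infty$ is the sphere packing constant.

## 1. Introduction

For a finite set $D\subset(0,\infty)$, let $\chi(\mathbb R^n,D)$ be the least number of colours needed to colour $\mathbb R^n$ with no monochromatic pair at a distance in $D$. Put
$$\overline\chi(\mathbb R^n;m)=\max_{|D|=m}\chi(\mathbb R^n,D),\qquad A_m=\{1,\sqrt2,\dots,\sqrt m\}.$$
Let $\delta_D(n)$ be the supremum of the upper densities of measurable subsets of $\mathbb R^n$ with no distance in $D$. For $D=\{1\}$ we write $\delta_1(n)$; this is often denoted $m_1(\mathbb R^n)$. Let $\Delta_n$ be the maximal density of a sphere packing in $\mathbb R^n$, not necessarily a lattice packing.

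### Previous results

Naslund [11, Theorem 1] proved
$$\overline\chi(\mathbb R^n;m)\ge\chi(\mathbb R^n,A_m)\ge\big(0.7998\ldots\sqrt{m+1}+o(1)\big)^n .$$
His Problem 1 asks whether $\chi(\mathbb R^n,A_m)\ge(C\sqrt m+o(1))^n$ for some $C>1$. Akhiiarov, Koshelev, Kupavskii and Raigorodskii [1] have since applied a refined polynomial method to $A_m$, but I know of no earlier solution of this problem.

For unrestricted distance sets, the record is due to Davies. We use his transfer theorem, whose second part relies on a theorem of Bukh [2].

**Theorem A** (Davies [4, Theorems 1.1 and 1.2]). *Let $n\ge4$. If all elements of $D$ have rational squares, then $\chi(\mathbb R^n,D)\ge1/\delta_D(n)$. Moreover, $\overline\chi(\mathbb R^n;m)\ge\delta_1(n)^{-m}$ for every $m\ge1$.*

Davies also proved $\delta_1(n)\le(2+o(1))^{-n}$ [4, Theorem 1.4]; see also [9]. Together with the upper bound of Hoffman [6] (see also [5]), this gives the best known estimates
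$$(2+o(1))^{mn}\le\overline\chi(\mathbb R^n;m)\le\big(3\sqrt3/2+o(1)\big)^{mn}.$$
Davies conjectured that for $m=1$ one of these two bases is tight.

### New results

**Theorem 1.** *There is an $n_0$ such that $\delta_1(n)\le2.02^{-n}$ for all $n\ge n_0$. Consequently,*
$$\overline\chi(\mathbb R^n;m)\ge2.02^{\,mn}\qquad(n\ge n_0,\ m\ge1).$$

In particular $\chi(\mathbb R^n)\ge2.02^n$ for large $n$, so the base $2$ is not tight. The constant $2.02$ is not optimized. It is chosen so that every inequality can be checked by hand.

**Theorem 2.** *There is an absolute constant $C_0$ such that, for all $n\ge5$ and $m\ge1$,*
$$\frac1{16mn}\cdot\frac{(\sqrt m)^n}{\Delta_n}\ \le\ \chi(\mathbb R^n,A_m)\ \le\ C_0\,n\log(mn)\,\frac{(\sqrt m+1)^n}{\Delta_n}.$$

The lower bound is the new part. The upper bound is essentially due to Kupavskii [10]. The Kabatiansky–Levenshtein bound $\Delta_n\le2^{-(0.599+o(1))n}$ [8] now gives, for every fixed $m$,
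$$\chi(\mathbb R^n,A_m)\ge\big(1.514\sqrt m+o(1)\big)^n ,$$
which solves Naslund's Problem 1. The packing exponent $0.6044$ announced by OpenAI (see [13, §6]) would replace $1.514$ by $1.520$. Theorem 2 also gives
$$\lim_{m\to\infty}\ \frac1{\sqrt m}\liminf_{n\to\infty}\chi(\mathbb R^n,A_m)^{1/n}=\liminf_{n\to\infty}\Delta_n^{-1/n}.$$
So improving the constant further is equivalent to improving the sphere packing exponent. We do not treat Naslund's extension to larger cliques.

### Method

We start from the radial autocorrelation of a distance-avoiding set, as in Oliveira and Vallentin [12]. In odd dimensions, its vanishing near a forbidden distance makes a function of one variable orthogonal to polynomials of low degree (Section 2). Theorem 2 follows quickly (Section 3).

Section 4 reduces Theorem 1 to finding a suitable subharmonic function, and Section 5 constructs one. The main term of that function recovers Davies's base $2$. The gain comes from the nonnegativity of the autocorrelation outside the unit ball, in the spirit of the sign condition of Cohn and Elkies [3].

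## 2. An orthogonality lemma

To bound $\delta_D(n)$ it suffices to consider closed periodic sets. Indeed, take a large cube in which a given set nearly attains its upper density. Pass to a compact subset of nearly the same measure, and repeat it periodically with gaps wider than $\max D$. Slicing periodic sets also shows that $\delta_D(n+1)\le\delta_D(n)$.

Let $n\ge5$ be odd and put $N=n-1$. Let $X\subset\mathbb R^n$ be closed and $T\mathbb Z^n$-periodic, with density $\delta>0$ and no distance in $D$. Write $\sum_\xi c_\xi e^{i\xi\cdot x}$ for the Fourier series of $1_X$, and set
$$f(x)=\delta^{-1}\operatorname{dens}\big(X\cap(X-x)\big)=\delta^{-1}\sum_\xi|c_\xi|^2e^{i\xi\cdot x}.$$
Let $g(r)$ be the mean of $f$ over the sphere $|x|=r$. Then $0\le g\le1$. Since $X-X$ is closed, $g$ vanishes on a neighbourhood of $D$.

Let $\nu$ be the even probability measure on $\mathbb R$ obtained by placing, for every $\xi$, mass $|c_\xi|^2/(2\delta)$ at each of $\pm|\xi|/N$. Then $\nu(\{0\})=\delta$. Put
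$$G(s)=\int e^{iNts}\,d\nu(t).$$
This function is real, even and continuous, and $|G|\le1$. The functions $f(x)$ and $G(x_1)$ have the same spherical means. Hence, for a constant $\omega_n>0$,
$$g(r)=\omega_n r^{2-n}\int_{-r}^rG(s)(r^2-s^2)^{N/2-1}\,ds.\tag{1}$$

**Lemma 3.** *If $d\in D$ and $P$ is a polynomial of degree less than $N$, then $\int_{-d}^dG(s)P(s)\,ds=0$.*

*Proof.* The integral in (1) vanishes for $r$ near $d$. Differentiate it up to $N/2-1$ times with respect to $r^2$. No boundary terms occur, so
$$\int_{-d}^dG(s)(d^2-s^2)^j\,ds=0\qquad(0\le j\le N/2-1).$$
This handles even $P$. For odd $P$ the integral vanishes because $G$ is even. ∎

## 3. Proof of Theorem 2

Let $V_n$ be the volume of the unit ball. The inequality $\Gamma(x+\frac12)\le\sqrt x\,\Gamma(x)$ gives $V_{n-1}/V_n\le\sqrt{(n+1)/(2\pi)}\le\sqrt n/2$.

**Lower bound.** First let $n$ be odd. Take $D=A_m$ and $R=\sqrt m$. We may assume $T>2R$, and we work on the torus $\mathbb R^n/T\mathbb Z^n$. The mean of $|X\cap B(x,R)|$ over $x\in X$ is
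$$W=\int_{|x|<R}f(x)\,dx=\int_{|x|<R}G(x_1)\,dx=V_{n-1}\int_{-R}^RG(s)(R^2-s^2)^{N/2}\,ds.$$

By Lemma 3, on each set $\{j-1\le s^2\le j\}$ with $1\le j\le m$, the function $G$ is orthogonal to all polynomials in $s^2$ of degree less than $N/2$. On that set we may therefore replace $(R^2-s^2)^{N/2}$ by $\pm P_j(s^2)$, where $P_j$ is the monic Chebyshev polynomial of degree $N/2$ for $[j-1,j]$. Its supremum norm on that interval is $2\cdot4^{-N/2}$. Thus
$$W\le V_{n-1}\cdot2R\cdot2^{1-N}\le4\sqrt{mn}\;2^{-n}V_n .$$

The set $X'=\{x\in X:|X\cap B(x,R)|\le2W\}$ has measure at least $\delta T^n/2$. Let $Y$ be a maximal subset of $X'$ with pairwise distances at least $R$. The balls $B(y,R)$, $y\in Y$, cover $X'$, so $\delta T^n/2\le2W|Y|$. The balls $B(y,R/2)$ form a packing, so $|Y|V_n(R/2)^n\le\Delta_nT^n$. Therefore
$$\delta\le16\sqrt{mn}\;m^{-n/2}\Delta_n .$$
Theorem A gives $\chi(\mathbb R^n,A_m)\ge m^{(n-1)/2}/(16\sqrt n\,\Delta_n)$ for odd $n$.

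For even $n$, apply this in dimension $n-1$. Stacking layers of a packing gives $\Delta_n\ge\frac{V_n}{2V_{n-1}}\Delta_{n-1}\ge\Delta_{n-1}/\sqrt n$, and the stated bound follows.

**Upper bound.** Put $d=\sqrt m+1$ and $T=2nd$. Take a periodic packing by balls of diameter $d$ with density at least $\frac23\Delta_n$. Choose a cube of side $T-d$ containing at least the average number of centres, and repeat these centres with period $T$. The resulting packing has density at least $\Delta_n/3$.

The union $U$ of the open balls of radius $\frac12$ about these centres has no distance in $[1,\sqrt m]$. The union $U'$ of the concentric open balls of radius $\frac12-\frac1{2n}$ has density at least $\beta=\Delta_nd^{-n}/12$.

Every point of the torus is within $\frac1{2n}$ of a grid with $J=\lceil Tn^{3/2}\rceil$ points per side. If $k>\beta^{-1}n\log J$, then by the union bound $k$ random translates of $U'$ cover the grid with positive probability. The corresponding translates of $U$ cover $\mathbb R^n$ and give a $k$-colouring. ∎

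## 4. Reduction to a problem in the complex plane

Define
$$Q(t)=\begin{cases}\operatorname{artanh}\sqrt{1-t^2}-\sqrt{1-t^2},&0<|t|\le1,\\0,&|t|\ge1,\end{cases}\qquad \kappa(\zeta)=-\tfrac12\log|\sin\arg\zeta^2|,$$
with arguments taken in $(-\pi,\pi]$.

A *barrier of level $L>0$* consists of a continuous function $u:\mathbb C\to\mathbb R$ and a compact set $K\subset\{\zeta\ne0:0<|\arg\zeta^2|<\pi/2\}$, both invariant under complex conjugation, such that:

- **(B1)** $u$ is subharmonic off $K$, and $u(\zeta)-|\operatorname{Im}\zeta|$ has a finite limit at infinity;
- **(B2)** $u\le Q$ on $\mathbb R\setminus\{0\}$;
- **(B3)** $u+\kappa\le L$ on $K$;
- **(B4)** $u(\zeta)>L$ whenever $\operatorname{Re}\zeta^2\le0$.

**Proposition 4.** *If a barrier of level $L$ exists, then $\delta_1(n)\le e^{-(n-1)L}$ for all sufficiently large odd $n$.*

We use the one-variable case of Hörmander's theorem [7, Theorem 4.4.2]. It states that if $\Omega\subset\mathbb C$ is open, $\varphi$ is subharmonic on $\Omega$, and $\int_\Omega|k|^2e^{-\varphi}<\infty$, then $\bar\partial v=k$ has a solution on $\Omega$ with
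$$\int_\Omega|v|^2e^{-\varphi}(1+|\zeta|^2)^{-2}\le\int_\Omega|k|^2e^{-\varphi}.$$

*Proof of Proposition 4.* Use the notation of Section 2 with $D=\{1\}$. Constants implied by $\ll$ depend only on the barrier, never on $n$ or $X$.

**Step 1: removing the short distances.** Put
$$p(t)=\frac N{2\pi}\int_{-1}^1G(s)e^{-iNts}\,ds .$$
This function is real, even and square integrable, and $|p|\le N/\pi$. We claim that
$$|p(t)|\le2N^2e^{-NQ(t)}\qquad(t\ne0).\tag2$$

This is clear if $NQ(t)\le1$. Otherwise define $y>0$ by $\cosh y=1/|t|$, so that $Q(t)=y-|t|\sinh y$ and $y>1/N$. By shifting the contour, the $k$th Fourier coefficient of $\vartheta\mapsto e^{-iNt\cos\vartheta}$ has modulus at most $e^{N|t|\sinh y-|k|y}$. The terms with $|k|<N$ form a polynomial of degree less than $N$ in $s=\cos\vartheta$. The remaining terms total at most $2e^{-NQ(t)}/(1-e^{-y})\le4Ne^{-NQ(t)}$. Lemma 3 now gives (2).

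Let $\mu=\nu-p(t)\,dt$. For $\phi\in L^1\cap L^2(\mathbb R)$ write $\hat\phi(t)=\int\phi(s)e^{iNts}ds$. By the theorems of Fubini and Plancherel,
$$\int\hat\phi\,d\mu=\int_{|s|>1}\phi(s)G(s)\,ds.\tag3$$
For $\zeta\notin\mathbb R$ and $\operatorname{Re}\lambda>0$, define the absolutely convergent integrals
$$S(\zeta)=\int\frac{d\mu(t)}{t-\zeta},\qquad\Theta(\lambda)=\int e^{-\lambda t^2}d\mu(t).$$
Applying (3) to a one-sided exponential gives
$$|S(\zeta)|\le e^{-N|\operatorname{Im}\zeta|}/|\operatorname{Im}\zeta|.\tag4$$

**Step 2: using $g\ge0$.** By (1) and Lemma 3, the mean of $G(x_1)1_{|x_1|>1}$ over the sphere $|x|=r$ is $g(r)1_{r>1}$. Apply (3) to a Gaussian and insert $n-1$ further Gaussian factors of integral $1$. This gives
$$\Theta(\lambda)=\Big(\frac{N^2}{4\pi\lambda}\Big)^{n/2}\int_{|x|>1}g(|x|)\,e^{-N^2|x|^2/(4\lambda)}\,dx.$$
Put $M=\sup_{\lambda>0}\Theta(\lambda)\le1$. Since $\Theta(\lambda)\to\nu(\{0\})$ as $\lambda\to+\infty$, we have $\delta\le M$. So it suffices to show that $M\le e^{-NL}$.

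Because $g\ge0$, comparison with the real parameter $|\lambda|/\cos\arg\lambda$ yields
$$|\Theta(\lambda)|\le M(\cos\arg\lambda)^{-n/2}.\tag5$$
Write $w=\zeta^2$ and $H(w)=\int(t^2-w)^{-1}d\mu(t)$. Since $\mu$ is even, $\zeta S(\zeta)=wH(w)$.

Suppose $0<\eta'<\arg w<\pi/2$. Then $H(w)=\int e^{\lambda w}\Theta(\lambda)\,d\lambda$, integrated along the ray $\arg\lambda=\pi/2-\arg w+\eta'$. By (5),
$$|\zeta S(\zeta)|\le\frac M{\sin\eta'}\,\big(\sin(|\arg w|-\eta')\big)^{-n/2}.\tag6$$
By conjugation, the same holds when $\eta'<-\arg w<\pi/2$.

**Step 3: two contours.** By (B1) and (B4), we can fix $\varepsilon>0$ and $0<\eta\le\pi/6$ so that
$$Z=\{0\}\cup\{\zeta\neq0:|\arg\zeta^2|\ge\pi/2-\eta\}$$
is disjoint from $K$ and $u\ge L+4\varepsilon$ on $Z$. Note that $|\zeta|\le2|\operatorname{Im}\zeta|$ on $Z$.

Fix a cycle $\Gamma$, disjoint from $K\cup Z\cup\mathbb R$, with winding number $1$ on $K$ and $0$ on $Z\cup\mathbb R$. By (B3), we may take it so close to $K$ that $u+\kappa<L+\varepsilon$ on $\Gamma$. Then (6), with a small fixed $\eta'$, gives
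$$e^{Nu}|S|\ll Me^{N(L+\varepsilon)}\quad\text{on }\Gamma.\tag7$$

For $\lambda>0$, let $\mathcal C$ consist of the rays $\arg w=\pm(\pi/2-\eta)$, $|w|\ge1/\lambda$, joined by the arc of $|w|=1/\lambda$ that crosses the negative axis. By Cauchy's formula and Fubini's theorem, $\Theta(\lambda)=\frac1{2\pi i}\int_{\mathcal C}e^{-\lambda w}H(w)\,dw$ for the appropriate orientation. The integral $\int_{\mathcal C}|e^{-\lambda w}|\,|dw|/|w|$ is finite and depends only on $\eta$. Hence
$$M\ll\sup_{z\in Z\setminus\{0\}}|zS(z)|.\tag8$$

We will prove that
$$|zS(z)|\ll B:=N^2e^{-N\varepsilon}\big(e^{-NL}+M\big)\qquad(z\in Z\setminus\{0\}).\tag9$$
For large $N$, (8) and (9) give $M\le\frac12(e^{-NL}+M)$, which proves the proposition.

If $|z|\ge2(L+\varepsilon)$, then (9) follows from (4). So fix $z\in Z$ with $0<|z|\le2(L+\varepsilon)$. All estimates below are uniform in $z$.

**Step 4: a test function.** By (B1), $u$ is uniformly continuous. Fix $0<\rho<\operatorname{dist}(K,Z\cup\mathbb R\cup\Gamma)$ such that $u$ changes by at most $\varepsilon$ over distances at most $\rho$. Fix a smooth function $\psi$ supported in $|\zeta|<\rho$ and equal to $1$ near $0$.

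Apply Hörmander's theorem on $\Omega=\mathbb C\setminus K$ with $\varphi=(N-1)u$ and $k(\zeta)=(\bar\partial\psi)(\zeta-z)/(\zeta-z)$. The solution $v$ is holomorphic near $z$. So $E_0(\zeta)=\psi(\zeta-z)-(\zeta-z)v(\zeta)$ is holomorphic on $\Omega$, satisfies $E_0(z)=1$, and obeys
$$\int_\Omega|E_0|^2e^{-(N-1)u}(1+|\zeta|^2)^{-3}\ll e^{-(N-1)(L+3\varepsilon)}.$$
The mean value inequality on discs of radius $\rho$ gives
$$|E_0(\zeta)|^2\ll(1+|\zeta|)^6e^{(N-1)(u(\zeta)-L-2\varepsilon)}\qquad\text{if }\operatorname{dist}(\zeta,K)>\rho.$$

Put $E=E_0\cdot(\sin\tau/\tau)^4$, where $\tau=(\zeta-z)/8$. By (B1), $|\sin\tau/\tau|^8\ll(1+|\zeta|)^{-8}e^{u(\zeta)}$. Thus $E(z)=1$ and
$$|E(\zeta)|^2\ll(1+|\zeta|)^{-2}e^{N(u(\zeta)-L-2\varepsilon)}\qquad\text{if }\operatorname{dist}(\zeta,K)>\rho.$$
The function $E^*(\zeta)=\overline{E(\bar\zeta)}$ satisfies the same bound. By (2), (B2) and (7),
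$$\int_{\mathbb R}|E|^2|p|\,dt\ll B,\qquad\max_\Gamma\,\big(|E|^2+|E^*|^2\big)|S|\ll B.\tag{10}$$

**Step 5: using $\nu\ge0$.** Suppose $F$ is holomorphic off $K$ and is $O(|\zeta|^{-1}e^{N|\operatorname{Im}\zeta|})$ at infinity. We claim that
$$\int F\,d\mu=\frac1{2\pi i}\int_\Gamma F(\zeta)S(\zeta)\,d\zeta.\tag{11}$$
By Cauchy's formula, there is an entire function $F_1$ with
$$F(t)=F_1(t)+\frac1{2\pi i}\int_\Gamma\frac{F(\zeta)}{t-\zeta}\,d\zeta$$
at all points $t$ of winding number $0$. It obeys the same growth bound as $F$. By the Paley–Wiener theorem, $F_1=\hat\phi$ for some $\phi\in L^2[-1,1]$. So $\int F_1\,d\mu=0$ by (3), and (11) follows.

First take $F=EE^*$. By (10) and (11), $\big|\int|E|^2d\mu\big|\ll B$. Since $\nu\ge0$, we have $|\mu|\le\mu+2|p|\,dt$. Therefore
$$\int|E|^2\,d|\mu|\ll B.\tag{12}$$

Next take $F(\zeta)=z(E(\zeta)^2-1)/(\zeta-z)$. Cauchy's theorem gives $\int_\Gamma S(\zeta)(\zeta-z)^{-1}d\zeta=0$, so (11) becomes
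$$zS(z)=\int\frac{zE(t)^2}{t-z}\,d\mu(t)-\frac1{2\pi i}\int_\Gamma\frac{zE(\zeta)^2S(\zeta)}{\zeta-z}\,d\zeta.$$
For real $t$ we have $|z/(t-z)|\le2$, and $z/(\zeta-z)$ is uniformly bounded on $\Gamma$. Now (10) and (12) give (9). ∎

## 5. An explicit barrier

**Proposition 5.** *There is a barrier of level $L=\log2+0.01$.*

We work in the variable $w=\zeta^2$. On $\mathbb C\setminus[\frac14,\infty)$, using principal square roots, put
$$a=\sqrt{1-w},\qquad b=\sqrt{1-4w},\qquad q=(2a-b)^2=5-8w-4ab.$$
Since $(2a-b)(2a+b)=3$, we have
$$q+9/q=10-16w,\qquad q(0)=1.\tag{13}$$
So $q$ is an inverse Joukowski map. It extends to a conformal map of $\mathbb C\setminus[\frac14,1]$ onto $0<|q|<3$. Also $|q|\to3$ at the slit, $q\to0$ at infinity, and $q<0$ on $(1,\infty)$.

### The main term

Define
$$u_0(w)=\log2+\log\Big|\frac{1+a}{1+b}\Big|+\operatorname{Re}(b-a).$$
This extends continuously to $\mathbb C$. Directly from the definition, $u_0(\zeta^2)-|\operatorname{Im}\zeta|\to0$ at infinity, and
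$$u_0(t^2)=Q(t)-Q(2t)\qquad(t\in\mathbb R\setminus\{0\}).\tag{14}$$

The functions $(a-b)/(2w)$ and $(q-1)/w$ are bounded and holomorphic off $[\frac14,\infty)$, and are $O(|w|^{-1/2})$ at infinity. Computing their jumps across the cut and using Cauchy's formula, we get
$$\frac{a-b}{2w}=\int_{1/4}^\infty\frac{\sigma(\xi)\,d\xi}{\xi-w},\qquad\frac{q-1}w=\int_{1/4}^1\frac{8\sqrt{1-\xi}\;\sigma(\xi)\,d\xi}{\xi-w},\tag{15}$$
where
$$\sigma(\xi)=\frac{\sqrt{4\xi-1}-\sqrt{\max(\xi-1,0)}}{2\pi\xi}\ge0 .$$
The derivative of $\log\frac{1+a}{1+b}+b-a$ is $(b-a)/(2w)$. Hence
$$u_0(w)=\log2+\int_{1/4}^\infty\log|1-w/\xi|\;\sigma(\xi)\,d\xi.\tag{16}$$
In particular, $u_0$ is subharmonic on $\mathbb C$ and harmonic near $0$.

### The correction

Write $q=re^{i\phi}$. Set $R_j(r)=r^j$ for $r\le1$, and
$$R_j(r)=\frac{(9/r)^j-r^j}{9^j-1}=\frac{\sinh(j\log(3/r))}{\sinh(j\log3)}\qquad(1\le r\le3).$$
Define
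$$h(w)=\frac{39R_1(r)\cos\phi-18R_3(r)\cos3\phi+2R_5(r)\cos5\phi}{2000}\qquad\text{if }|\phi|\le\frac\pi2,$$
and put $h=0$ elsewhere, including on $[\frac14,1]$. Then $h$ is continuous, tends to $0$ at infinity, and has $h(0)=23/2000=0.0115$.

Let $\Sigma$ be the arc in the $w$-plane on which $r=1$ and $|\phi|\le\pi/2$. On $\Sigma$,
$$2000\,h=\cos\phi\,\big(23+48\sin^2\phi+32\sin^4\phi\big)\ge0.\tag{17}$$
In the half-disc $\{|q|<3,\ \operatorname{Re}q>0\}$, the function $h$ is harmonic off $r=1$, and it vanishes on the boundary. So $h\ge0$ by the maximum principle. At every point off $\Sigma$, either $h$ is harmonic nearby or $h$ vanishes at that point. Hence $h$ is subharmonic off $\Sigma$.

The jump $\partial_rh|_{r=1+}-\partial_rh|_{r=1-}$ at $\phi=0$ equals
$$\frac1{1000}\Big(-39\cdot\frac98+54\cdot\frac{9^3}{9^3-1}-10\cdot\frac{9^5}{9^5-1}\Big)>0 .$$
The jump stays positive for small $\phi$. So in every sufficiently small disc about $w=0$, the function $h$ is subharmonic and not harmonic.

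Put
$$\tilde u(\zeta)=u_0(\zeta^2)+h(\zeta^2)-0.0015,$$
so that $\tilde u(0)=L$. We check three inequalities.

### (i) $\tilde u\le Q$ on $\mathbb R\setminus\{0\}$

For $|t|\ge\frac12$ we have $h(t^2)=0$, and (14) suffices.

For $0<|t|<\frac12$ we have $1<q<3$ and $0<b<1$. The hyperbolic sine formula shows that $0\le R_5\le R_3$. Also
$$R_1=\frac{9/q-q}8=ab\le\frac{1+a^2}2\,b=\frac{7b+b^3}8 .$$
Since $Q(2t)=\operatorname{artanh}b-b\ge b^3/3$, we obtain
$$h(t^2)-Q(2t)\le\frac{39(7b+b^3)}{16000}-\frac{b^3}3\le0.0171\,b-0.33\,b^3 .$$
The maximum of the right side over $b\geq0$ is $0.0114\sqrt{0.0171/0.99}<0.0015$. Now (14) gives (i).

### (ii) $\tilde u+\kappa\le L$ when $\zeta^2\in\Sigma\setminus\{0\}$

On $\Sigma$ we have $2a-b=e^{i\theta}$, where $\theta=\phi/2$ and $|\theta|\le\pi/4$. Write $c=\cos\theta$, $s=\sin\theta$ and $x=s^2\in(0,\frac12]$. Then
$$a=c-\tfrac i2s,\qquad b=c-2is,\qquad w=\tfrac54s^2+isc.$$
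In particular $0<|\arg w|<\pi/2$. Substituting gives
$$u_0=\log2+\tfrac12\log\frac{5+3c}{4(5-3c)},\qquad\kappa=\tfrac14\log\frac{25-9c^2}{16c^2}.$$
Thus $u_0+\kappa=\log2-\gamma$, where
$$\gamma=\tfrac14\log\frac{256c^2(5-3c)}{(5+3c)^3}.$$
We must show that $h-h(0)\le\gamma$.

Using first $\log y\ge1-1/y$ and then $2c\le2-x$, we get
$$\gamma\ge\frac{x\,(795c^2-350c-125)}{1024\,(1-x)(5+2c-3c^2)}\ge\frac{x\,(320-620x)}{1024\,(1-x)(4+2x)}\ge\frac{x\,(320-620x)}{4096\,(1-x/2)}.$$
Therefore
$$2000\,\gamma\ge x(156-303x)(1+x/2)\ge x\,(156-225x-152x^2).$$
On the other hand, (17) with $\cos\phi=1-2x$ gives
$$2000\,(h-h(0))=x\,(146-64x-1664x^2+2560x^3-1024x^4).$$
It remains to check that
$$10-161x+(1512-2560x+1024x^2)\,x^2\ge0\qquad(0\le x\le\tfrac12).$$

The bracket is decreasing on this interval. For $x\le\frac14$ it is at least $936$, and $161^2<40\cdot936$. For $\frac14\le x\le\frac12$ it is at least $488$, and $10-161x+488x^2$ is increasing there, with value $\frac14$ at $x=\frac14$. This proves (ii).

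### (iii) $\tilde u>L$ when $\operatorname{Re}\zeta^2\le0$ and $\zeta\ne0$

Here (13) gives $(r+9/r)\cos\phi\ge10$, so $r\le1$ and $|\phi|<\pi/2$. Thus $2000\,h=\operatorname{Re}(39q-18q^3+2q^5)$.

The inequalities $0\le\operatorname{Re}(1-q^j)\le j^2\operatorname{Re}(1-q)$ hold on the unit circle, and hence in the unit disc by harmonicity. Therefore
$$h(0)-h(w)\le\tfrac{89}{2000}\operatorname{Re}(1-q).$$

For $\xi>0$, the number $Y=1-w/\xi$ has $\operatorname{Re}Y\ge1$ and $|Y|>1$. So
$$\operatorname{Re}\frac{-w}{\xi-w}=1-\frac{\operatorname{Re}Y}{|Y|^2}\le1-|Y|^{-2}\le2\log|Y|.$$
By (15) and (16), it follows that $u_0(w)>\log2$ and $\operatorname{Re}(1-q)\le16\,(u_0(w)-\log2)$. Since $16\cdot89<2000$, we conclude that $u_0(w)+h(w)>\log2+h(0)$. This is (iii).

### Proof of Proposition 5

Choose an open disc $\mathbb D$ centred at $\zeta=0$, so small that $\tilde u$ is subharmonic near $\overline{\mathbb D}$ and $Q(t)\ge\max_{\overline{\mathbb D}}\tilde u$ for all real $t\in\mathbb D\setminus\{0\}$. This is possible because $Q(t)\to\infty$ as $t\to0$.

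Let $u$ equal $\tilde u$ outside $\mathbb D$, and the Poisson integral of $\tilde u|_{\partial\mathbb D}$ inside $\mathbb D$. Put
$$K=\{\zeta:\zeta^2\in\Sigma\}\setminus\mathbb D.$$
The set $K$ is compact, and it lies in the required sectors by the formula for $w$ in (ii). Both $u$ and $K$ are invariant under conjugation.

The function $u$ is continuous and subharmonic off $K$, and $u(\zeta)-|\operatorname{Im}\zeta|\to-0.0015$ at infinity. This is (B1). Condition (B2) follows from (i) and the choice of $\mathbb D$. Condition (B3) follows from (ii), since $u=\tilde u$ on $K$.

Finally, $u\ge\tilde u$ everywhere. Since $\tilde u$ is not harmonic in $\mathbb D$, we also have $u(0)>\tilde u(0)=L$. Together with (iii), this gives (B4). ∎

### Proof of Theorem 1

Propositions 4 and 5, with $\delta_1(n+1)\le\delta_1(n)$, give $\delta_1(n)\le(2e^{0.01})^{-(n-2)}$ for all large $n$. Since $2e^{0.01}>2.02$, it follows that $\delta_1(n)\le2.02^{-n}$ for all large $n$. Theorem A then gives $\overline\chi(\mathbb R^n;m)\ge2.02^{mn}$ for every $m$. ∎
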